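# ON $p$-SUMMABLE FREDHOLM MODULES AND CONFORMAL DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We determine the best degree of summability of Kasparov's $\gamma$-element for a non-elementary word hyperbolic group $\Gamma$. Let $Q$ be the Ahlfors regular conformal dimension of the boundary of $\Gamma$, and let $1<p<\infty$. If $p>Q$, then $\gamma$ and all its multiples are represented by Fredholm modules for $C^*_r(\Gamma)$ which are $p$-summable over the group ring. If $p<Q$, then every even module of this kind has index zero, so $\gamma$ has no such representative. The lower bound rests on the estimate*
$$\Big\Vert\sum_{x\in X}\lambda(x)\Big\Vert\le C\,(1+\log|X|)^2\Big(\sum_{x\in X}(1+|x|)\Big)^{1/2}$$
*for finite sets $X\subset\Gamma$. As a consequence, the conformal dimension of a one-ended hyperbolic group is at least that of any hyperbolic group which embeds coarsely in it.*

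## 0. Introduction

Our subject is the exponent $p$ in Connes' notion of a bounded $p$-summable Fredholm module [Co1,2]. We identify its best value for the group algebras of hyperbolic groups. The statement requires a little notation. Let $\Gamma$ be a group with identity $o$, finite symmetric generating set $S$ and word length $|g|$. We write $\lambda$ for its left regular representation and ${\cal C}_p$ for the Schatten ideals. Hilbert spaces are separable. A unitary representation $\pi$ is *tempered* if $\Vert\pi(f)\Vert\le\Vert\lambda(f)\Vert$ for all $f\in\mathbb C\Gamma$, that is, if it extends to $C^*_r(\Gamma)$.

**Definition 0.1 ([Co1,2], [CPS]).** *An **odd Fredholm module for $\Gamma$** is a triple $({\cal H},\pi,F)$, where $\pi$ is a unitary representation on ${\cal H}$ and $F$ is a bounded self-adjoint operator such that ${\bf 1}-F^2$ and all $[F,\pi(g)]$ are compact. It is **tempered** if $\pi$ is tempered, and **$p$-summable** if*

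*(1) $|{\bf 1}-F^2|^{1/2}\in{\cal C}_p$; and*

*(2) $[F,\pi(g)]\in{\cal C}_p$ for every $g\in\Gamma$.*

*An **even** module has in addition an invariant grading ${\cal H}={\cal H}_+\oplus{\cal H}_-$ for which $F$ is odd. Its **index** is that of $F:{\cal H}_+\to{\cal H}_-$.*

In the terminology of [CPS], a tempered $p$-summable module is a bounded $p$-summable pre-Fredholm module for $C^*_r(\Gamma)$ whose dense subalgebra contains $\mathbb C\Gamma$. Even and odd modules define elements of $R_j(\Gamma)=KK_j^\Gamma(\mathbb C,\mathbb C)$, with $j=0$ and $j=1$ respectively.

For an unbounded module $({\cal H},D)$ the exponent measures the growth of the eigenvalues of $D$, and is a metric dimension. Connes [Co1] in the even case, and Carey, Phillips and Sukochev [CPS] in the odd case, proved that passing from $D$ to ${\rm sgn}(D)$ preserves $p$-summability (see also [PS]). For groups of polynomial growth there is a converse, with a loss in the exponent [SWW]. For a non-amenable group, however, $C^*_r(\Gamma)$ has no finitely summable unbounded module at all [Co3]. This leaves the following question.

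*$I$. When no unbounded module is available, what does the best exponent of a bounded module measure?*

On a manifold, bounded modules encode conformal rather than metric information [CST], which suggests that the answer should be a conformal invariant. But few obstructions to the summability of bounded modules are known, as is pointed out in [GM] and [Ge] (for recent work on finite summability see [DGL]). Cohomological arguments, as in [DV], give integer lower bounds. Puschnigg [Pu] used fixed point properties to exclude every finite exponent for higher rank lattices.

Hyperbolic groups are the natural test case. For these, Kasparov and Skandalis [KS] constructed the $\gamma$-element, an idempotent of index one in the ring $R_0(\Gamma)$. The summand $\gamma R_j(\Gamma)$ is the part of $R_j(\Gamma)$ detected by the classifying space for proper actions. For a free group, $\gamma$ is the class of the tempered module in Connes' proof that $C^*_r(\Gamma)$ has no non-trivial projections [Co1].

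*$II$. For which $p$ is the $\gamma$-element of a hyperbolic group represented by a tempered $p$-summable module?*

Emerson and Nica [EN] obtained such representatives under extra hypotheses on $\Gamma$. Their exponents exceed both $2$ and the Hausdorff dimension of a visual metric on the boundary $\partial\Gamma$. Existence in general is due to Cabrera and Puschnigg.

**Proposition 0.2 ([CaP]).** *The $\gamma$-element of a hyperbolic group is represented by a tempered $p$-summable module for some finite $p$, which can be bounded in terms of $|S|$ and the hyperbolicity constant.*

We shall not use this result. Let $Q(\Gamma)$ denote the Ahlfors regular conformal dimension of $\partial\Gamma$, an invariant going back to Pansu [Pa1] which is recalled in Section 1. It is at least $1$ unless $\Gamma$ is virtually free. A map between finitely generated groups is called *regular* if it is Lipschitz and its fibres have bounded cardinality. Coarse embeddings are regular, and so in particular are inclusions of finitely generated subgroups. Our main result answers $II$ for all $p>1$ other than the critical value, and thereby answers $I$ for hyperbolic groups.

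**Theorem 0.3.** *Let $\Gamma$ be a non-elementary hyperbolic group and let $1<p<\infty$.*

*(i) If $p>Q(\Gamma)$, then every element of $\gamma R_j(\Gamma)$, $j=0,1$, and in particular $\gamma$ itself, is represented by a $p$-summable module whose representation is contained in a multiple of $\lambda$.*

*(ii) Suppose that $\Gamma$ has a tempered even $p$-summable module of non-zero index. Then $p\ge Q(\Gamma)$. More generally, $p\ge Q(\Gamma')$ for every non-elementary hyperbolic group $\Gamma'$ which admits a regular map to $\Gamma$.*

The two parts have independent proofs. Part (i) combines the deformed Rips complex used by Lafforgue [La] with the Besov functions of Bourdon and Pajot [BP]. The use of boundary functions to produce summable modules comes from [EN].

Part (ii) is the main point, and it assumes nothing about how the module was constructed. We show that a non-zero index forces finitely many matrix coefficients of the conjugates of $F$ to oscillate along every sufficiently large path in the boundary. Their gradients then control the combinatorial modulus. The nearest commutative result is the theorem of Bourdon and Kleiner [BK2] that $Q(\Gamma)$ is the exponent above which Besov functions separate the points of $\partial\Gamma$.

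**Corollary 0.4.** *Let $\Gamma$ be a non-elementary hyperbolic group with the Haagerup property and let $1<p<\infty$. If $p>Q(\Gamma)$, every class in the $K$-homology of $C^*_r(\Gamma)$ has a representative which is $p$-summable over $\mathbb C\Gamma$. If $p<Q(\Gamma)$, this is false.*

The theorem also has a consequence in which no operators appear.

**Corollary 0.5.** *Let $\Gamma'$ and $\Gamma$ be non-elementary hyperbolic groups, with $\Gamma$ not virtually free. If $\Gamma'$ embeds coarsely in $\Gamma$, or merely admits a regular map to $\Gamma$, then $Q(\Gamma')\le Q(\Gamma)$.*

This is classical for quasi-isometric embeddings. For coarse embeddings it follows from [Pa2] and [HMT] for special groups $\Gamma'$, such as rank one lattices. We do not know a reference for the general case.

Section 1 states the results we quote. Theorem 0.3 is proved in Section 2. Section 3 contains the corollaries, examples, and a lower bound which applies to odd modules. The estimate displayed in the abstract is proved in the Appendix.

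## 1. Preliminaries

From now on $\Gamma$ is non-elementary hyperbolic, and $C$ denotes a constant which may change from line to line. Our reference for hyperbolic groups is [GH]. We write $(y|z)_x$ for the Gromov product in the Cayley graph, and $(y|z)=(y|z)_o$. Triangles are $\delta$-thin: on geodesics from $x$ to $y$ and from $x$ to $z$, the points at a distance $t\le(y|z)_x$ from $x$ are at most $\delta$ apart.

Let $\overline\Gamma=\Gamma\cup\partial\Gamma$. Fix a visual metric $d_\infty$ on $\partial\Gamma$, so that $d_\infty(\zeta,\omega)$ is comparable to $a^{-(\zeta|\omega)}$ for some $a>1$. For each $\zeta\in\partial\Gamma$ fix a geodesic ray $n\mapsto\zeta(n)$ from $o$ to $\zeta$. Uniformly in $n,\zeta,\omega$,
$$\hbox{a bound on either of }\ |\zeta(n)^{-1}\omega(n)|\ \hbox{ and }\ a^nd_\infty(\zeta,\omega)\ \hbox{ gives a bound on the other.}\tag{1.1}$$
Every $g\in\Gamma$ lies within a bounded distance of $\zeta_g(|g|)$ for some $\zeta_g\in\partial\Gamma$.

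A metric is *Ahlfors regular of dimension $q$* if some measure gives every ball of radius $r$, up to the diameter, a mass comparable to $r^q$. Visual metrics are Ahlfors regular [Coo], hence doubling and uniformly perfect. A metric $d'$ is *quasisymmetric* to $d_\infty$ if, for some homeomorphism $\eta$ of $[0,\infty)$,
$$d_\infty(\zeta,\omega)\le t\,d_\infty(\zeta,\omega')\quad\Longrightarrow\quad d'(\zeta,\omega)\le\eta(t)\,d'(\zeta,\omega').$$
The number $Q(\Gamma)$ is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to $d_\infty$.

Let ${\cal P}$ be a family of non-empty subsets of a finite set $V$. A function $\rho:V\to[0,\infty)$ is *admissible* if its sum over each member of ${\cal P}$ is at least $1$. The *modulus* ${\rm Mod}_q({\cal P})$ is the minimum of $\sum\rho^q$ over admissible $\rho$. It is subadditive in ${\cal P}$, since we may take maxima of admissible functions. It is non-increasing in $q$, since we may assume $\rho\le1$.

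Let $V_m$ be a maximal $a^{-m}$-separated subset of $\partial\Gamma$, and fix $\Lambda\ge2$. For $\zeta\in\partial\Gamma$ and integers $i,n\ge0$, let ${\cal P}(\zeta,i,n)$ consist of the finite sequences (*chains*) in $V_{i+n}\cap B(\zeta,\Lambda a^{-i})$ whose steps are at most $\Lambda a^{-i-n}$ and whose endpoints are at least $\Lambda^{-1}a^{-i}$ apart. When computing moduli we identify a chain with its set of points. Put
$$M_q(n)=\sup_{\zeta,i}\ {\rm Mod}_q\,{\cal P}(\zeta,i,n).$$

**Lemma 1.1 (Carrasco Piaggio [Ca]).** *Let $q>1$. If $\liminf_k M_q(bk)=0$ for every $\Lambda\ge2$ and every positive integer $b$, then $Q(\Gamma)\le q$.*

This is one half of the theorem, also obtained by Keith and Kleiner, that the Ahlfors regular conformal dimension of a compact, doubling, uniformly perfect space is the critical exponent of the combinatorial modulus. The chains in [Ca] join a ball to the complement of its double, and the ratio $a^b$ of successive scales is large. For $\Lambda$ and $k$ large, each such chain contains a member of the corresponding family ${\cal P}(\zeta,bi,bk)$.

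For the upper bound we need the following. We include the short proof.

**Lemma 1.2 (cf. [BP]).** *If $p>Q(\Gamma)$, the functions $f\in C(\overline\Gamma)$ with $\sum_{g\in\Gamma,\,s\in S}|f(gs)-f(g)|^p<\infty$ are dense in $C(\overline\Gamma)$.*

**Proof.** Take an Ahlfors regular metric $d'$ of dimension $q<p$ which is quasisymmetric to $d_\infty$. For $|g|=n$ large, let $r_g$ be the $d'$-distance from $\zeta_g$ to the complement of the visual ball $B(\zeta_g,a^{-n})$. By (1.1) these visual balls have bounded overlap for each $n$, so $\sum_{|g|=n}r_g^q\le C$.

Also by (1.1), $d_\infty(\zeta_g,\zeta_{gs})\le Ca^{-n}$. Quasisymmetry gives $d'(\zeta_g,\zeta_{gs})\le Cr_g$. Quasisymmetric maps of compact uniformly perfect spaces are Hölder continuous ([He], Chapter 11), so also $d'(\zeta_g,\zeta_{gs})\le Ca^{-\alpha n}$ for some $\alpha>0$. Hence
$$\sum_{g,s}d'(\zeta_g,\zeta_{gs})^p\le C\sum_n a^{-\alpha n(p-q)}<\infty .$$
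A $d'$-Lipschitz function $f$ on $\partial\Gamma$ therefore extends, by $f(g)=f(\zeta_g)$, to a function of the required kind. Such functions, together with the finitely supported functions on $\Gamma$, span a dense subspace. $\square$

Let $d$ be the Green metric of the simple random walk on $\Gamma$. By [An] and [BHM] it is left invariant and bi-Lipschitz equivalent to the word metric, and there is $C_0\ge\max_{s\in S}d(o,s)$ such that
$$d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+C_0,\tag{1.2}$$
$$d(x,v)+d(v,y)\le d(x,y)+C_0\quad\hbox{if $v$ lies on a word geodesic from $x$ to $y$.}\tag{1.3}$$
Moreover the Martin compactification is $\overline\Gamma$. Thus, for each $h\in\Gamma$,
$$\beta_h(x):=d(x,h)-d(x,o)\quad\hbox{extends continuously to }\overline\Gamma.\tag{1.4}$$

Finally we record what we need about $\gamma$. Let $Z$ be a locally compact, cocompact model of the universal proper $\Gamma$-space [MS].

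**(K1)** If $x,y\in R_j(\Gamma)$ have the same image in $RKK^\Gamma_j(Z;\mathbb C,\mathbb C)$, then $\gamma x=\gamma y$. This holds because $\gamma$ factors through a proper algebra [KS].

**(K2)** If $Y$ is a compact metrisable amenable $\Gamma$-space, then $\gamma$ acts as the identity on $KK_j^\Gamma(C(Y),\mathbb C)$ ([Tu]; see also [MN]).

A bounded self-adjoint Fredholm operator $T$ commuting with $\Gamma$ modulo compacts defines a module with $F={\rm sgn}(T)$. Here ${\bf 1}-F^2$ has finite rank and $F$ is a Cauchy integral of the resolvent of $T$. So the module is $p$-summable if $T$ commutes with $\Gamma$ modulo ${\cal C}_p$. Similarly, a norm continuous equivariant family $(T_z)_{z\in Z}$ of self-adjoint Fredholm operators defines, after applying a continuous normalising function, a class in $RKK^\Gamma_j(Z;\mathbb C,\mathbb C)$. When $j=0$ the operators are required to be odd.

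## 2. Commutator and modulus estimates

We need three Propositions. The first is the construction behind Theorem 0.3(i), and the other two lead to part (ii).

Put $R=4C_0$. Let $\Delta$ be the set of simplices of the Rips complex, that is, of non-empty subsets of $\Gamma$ of $d$-diameter at most $R$. Let ${\cal H}_0$ be the space of square summable alternating chains, with unit vectors $v_0\wedge\dots\wedge v_k$ and grading operator $J=(-1)^k$. There are finitely many orbits of simplices and their stabilisers are finite, so ${\cal H}_0$ is contained in a multiple of $\lambda$. Let $\partial$ be the simplicial boundary.

For a finitely supported probability measure $\mu$ on $\Gamma$, let $\theta_\mu(\sigma)$ be the mean of $\sum_g\mu(g)d(g,v)$ over the vertices $v$ of $\sigma$. Regard $\theta_\mu$ as a diagonal operator and set
$$\partial_\mu=e^{t\theta_\mu}\,\partial\,e^{-t\theta_\mu},\qquad D_\mu=\partial_\mu+\partial_\mu^* .$$
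The matrix entries of $D_\mu$ are bounded by $e^{tR}$, and vanish unless one simplex is a codimension one face of the other. Thus $D_\mu$ is bounded and odd. It depends norm continuously on $\mu$ when the support is confined to a finite set, and $gD_\mu g^{-1}=D_{g\mu}$. We write $\theta$ and $D$ when $\mu=\delta_o$.

**Proposition 2.1.** *For $t$ sufficiently large the following hold.*

*(a) Each $D_\mu$ is Fredholm, and its kernel is spanned by the function $e^{-t\theta_\mu}$ on the vertices.*

*(b) Each $D_\mu-D$ is compact.*

*(c) If $p>Q(\Gamma)$, then $D$ is a norm limit of odd self-adjoint operators which commute with $\Gamma$ modulo ${\cal C}_p$.*

**Proof.** (a) We use Rips' contraction. If $d(o,v)\le R/2$, put $\kappa v=o$. Otherwise let $\kappa v$ be the first vertex with $d(v,\kappa v)\ge R/2$ on a word geodesic from $v$ to $o$. In the second case (1.3) gives
$$d(v,\kappa v)\le R/2+C_0,\qquad d(o,\kappa v)\le d(o,v)-R/2+C_0 .$$
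So there is $c_0>0$ such that $d(o,\kappa v)\le d(o,v)-c_0$ for all $v\ne o$.

Suppose that $d(v,w)\le R$ and $d(o,w)\le d(o,v)$. Then $d(\kappa v,w)\le R$. This is clear in the first case. In the second, (1.2) applied to $\kappa v,w,v,o$ gives $d(\kappa v,w)\le R/2+2C_0=R$.

Order $\Gamma$ totally so that $d(o,\cdot)$ is non-decreasing. Write each simplex as $\sigma=v\wedge\sigma'$, with $v$ its largest vertex. By what we have just shown, $h\sigma=\kappa v\wedge\sigma$ is a simplex or zero. Put $\psi={\bf 1}-\partial h-h\partial$. Every face of $\sigma$ other than $\sigma'$ has largest vertex $v$, and expanding gives
$$\psi v=\kappa v,\qquad \psi(v\wedge\sigma')=\kappa v\wedge\sigma'-\kappa v'\wedge\sigma',$$
where $v'$ is the largest vertex of $\sigma'$. Thus $\psi$ fixes $o$. It sends any other simplex to simplices on which $\theta$ is smaller by at least $c_0/N_0$, where $N_0$ is the largest cardinality of a simplex.

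The matrices of $h$ and $\psi$ have boundedly many non-zero entries in each row and column. Let $h_t$ and $\psi_t$ be their conjugates by $e^{t\theta}$. These are bounded, they preserve $\mathbb Co$, and
$$\partial_{\delta_o}h_t+h_t\partial_{\delta_o}={\bf 1}-\psi_t .$$
On ${\cal H}_0/\mathbb Co$ the norm of $\psi_t$ is at most $Ce^{-tc_0/N_0}$. Fix $t$ so that this is less than $1$. Then ${\bf 1}-\psi_t$ is an invertible, null-homotopic chain map of the quotient complex, which is therefore exact.

So the homology of $\partial_{\delta_o}$ is one dimensional and lies in degree zero. The same holds for $\partial_\mu$, which is similar to $\partial_{\delta_o}$ because $\theta_\mu-\theta$ is bounded. Finite dimensional homology implies closed range. By the Hodge decomposition, $D_\mu$ is Fredholm, with a one dimensional kernel in degree zero. A function $\xi$ on the vertices satisfies $\partial_\mu^*\xi=0$ exactly when $e^{t\theta_\mu}\xi$ is constant. This proves (a).

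(b) Let $\tau$ be a face of $\sigma$. Let $\beta_{\tau\sigma}\in C(\overline\Gamma)$ be the mean of the functions $\beta_v$ of (1.4) over $v\in\tau$, minus their mean over $v\in\sigma$. Then
$$\theta_\mu(g\tau)-\theta_\mu(g\sigma)=\sum_x\mu(x)\,\beta_{\tau\sigma}(g^{-1}x).\tag{2.1}$$
For fixed $x$, continuity on $\overline\Gamma$ gives $\beta_{\tau\sigma}(g^{-1}x)-\beta_{\tau\sigma}(g^{-1})\to0$ as $g\to\infty$. There are finitely many orbits of pairs $(\tau,\sigma)$. Hence the entries of $D_\mu-D$ tend to zero at infinity, and (b) follows.

(c) For an oriented simplex $\sigma$, let $W_\sigma:\ell^2(\Gamma)\to{\cal H}_0$ be the bounded equivariant map $\delta_g\mapsto g\sigma$. For $f\in C(\overline\Gamma)$, let $M_f$ be multiplication by $g\mapsto f(g^{-1})$. By (2.1), $\partial_{\delta_o}$ is a finite sum of operators $W_\tau M_fW_\sigma^*$, where $f$ is a constant multiple of $e^{t\beta_{\tau\sigma}}$.

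The operator $\lambda(s)M_f\lambda(s)^{-1}-M_f$ is diagonal, with entries $f(g^{-1}s)-f(g^{-1})$. It therefore suffices to approximate each $f$ by Lemma 1.2 and add the adjoint. $\square$

We turn to the lower bound. Let $K\ge1$ and $a>1$. A *$(K,a)$-fan of length $n$* is a random sequence $g_0=o,g_1,\dots,g_n$ in $\Gamma$, defined on a finite probability space, such that
$$|g_k^{-1}g_{k+1}|\le K,\qquad \mathbb P(g_k=g)\le Ka^{-k}\quad\hbox{for all $k$ and $g$.}$$
The index is used only in the next Proposition.

**Proposition 2.2.** *Let $\pi$ be a tempered representation preserving ${\cal H}_+$ and ${\cal H}_-$, and let $T:{\cal H}_+\to{\cal H}_-$ be Fredholm of positive index. Put $T_g=\pi(g)T\pi(g)^{-1}$, and suppose that $T_g-T\in{\cal C}_p$ for all $g$, where $1<p<\infty$. Given $K$ and $a$, there are an integer $m$ and finite sets $E_\pm\subset{\cal H}_\pm$ with the following property. For every $(K,a)$-fan of length $n\ge m$, there are two values $g,g'$ of $g_n$, and vectors $\xi\in E_+$, $\eta\in E_-$, with*
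$$|\langle(T_g-T_{g'})\xi,\eta\rangle|\ge1 .$$

**Proof.** Let $\Pi$ be the finite rank projection onto $\ker T$. After multiplying $T$ by a constant, we have for unit vectors $\xi\in{\cal H}_+$
$$\Vert T_g\xi\Vert\ge1-\Vert\Pi\pi(g)^{-1}\xi\Vert .\tag{2.2}$$
Let $b\in{\cal C}_p$ and $r>p$. Corollary A.2, applied to $b^*b$, gives
$$\sum_{|g|\le N}\Vert b\,\pi(g)^{-1}\xi\Vert^{2r}\le CN\log^4N,$$
uniformly in the unit vector $\xi$. Since $|g_k|\le Kk$, it follows that
$$\mathbb E\,\Vert b\,\pi(g_k)^{-1}\xi\Vert\le\big(C(1+k)^2a^{-k}\big)^{1/(2r)} .$$
This bound is summable in $k$, and is independent of $\xi$ and of the fan.

Now $T_{g_{k+1}}-T_{g_k}=\pi(g_k)(T_h-T)\pi(g_k)^{-1}$ with $|h|\le K$. Apply the last estimate to $\Pi$ and to these finitely many operators $T_h-T$. We obtain $m$ such that, for all fans of length $n\ge m$ and all unit vectors $\xi$,
$$\mathbb E\,\Vert(T_{g_n}-T_{g_m})\xi\Vert\le\tfrac1{10},\qquad \mathbb E\,\Vert T_{g_m}\xi\Vert\ge\tfrac9{10}.\tag{2.3}$$
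The second inequality uses (2.2).

The convex hull of $\{T_g:|g|\le Km\}$ is norm compact. Each of its elements is a compact perturbation of $T$, and so has positive index and a non-zero kernel. Hence there is a finite set $E_+$ of unit vectors such that every $A$ in this hull satisfies $\Vert A\xi\Vert<1/10$ for some $\xi\in E_+$. Let $E_-$ consist of the non-zero vectors $(T_g-T_{g'})\xi$, with $|g|,|g'|\le Km$ and $\xi\in E_+$, rescaled to have norm $2$.

Given a fan, put $A=\mathbb E\,T_{g_m}$ and choose $\xi\in E_+$ with $\Vert A\xi\Vert<1/10$. Let $(g'_k)$ be an independent copy of the fan. By convexity and (2.3),
$$\mathbb E\,\Vert(T_{g_m}-T_{g'_m})\xi\Vert\ge\mathbb E\,\Vert T_{g_m}\xi-A\xi\Vert\ge\tfrac8{10}.$$
Using (2.3) again, there is an outcome for which
$$\Vert(T_{g_m}-T_{g'_m})\xi\Vert-\Vert(T_{g_n}-T_{g_m})\xi\Vert-\Vert(T_{g'_n}-T_{g'_m})\xi\Vert\ge\tfrac12 .$$
Let $\eta\in E_-$ point along $(T_{g_m}-T_{g'_m})\xi$. Then $|\langle(T_{g_n}-T_{g'_n})\xi,\eta\rangle|\ge1$. $\square$

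For a general tempered representation, Proposition 2.2 will not show directly that the moduli tend to zero. It will show that they grow very slowly on average, and the next result says that this is enough. Its proof refines the argument by which [BK1] shows that the modulus is unbounded below the critical exponent.

**Proposition 2.3.** *Fix $\Lambda\ge2$ and $r>1$, and suppose that*
$$\sum_{n\le N}M_r(n)\le CN\log^4N,\qquad N\ge2.\tag{2.4}$$
*Then $\liminf_kM_q(bk)=0$ for every $q>r$ and every positive integer $b$.*

**Proof.** For $\omega\in V_{i+n}$, let ${\cal P}_\omega$ consist of the chains in ${\cal P}(\zeta,i,n)$ which pass through $\omega$. We first show that, for large $n$,
$${\rm Mod}_r({\cal P}_\omega)\le Cn^{1-r}\log^4n.\tag{2.5}$$
Choose $j_0$ with $a^{j_0}\ge4\Lambda$. For $j_0\le j\le n-j_0$ put $t_j=a^{-i-j}$, and let $A_j$ be the annulus $t_j/4\le d_\infty(\cdot,\omega)\le2t_j$. These annuli have bounded overlap.

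A chain in ${\cal P}_\omega$ has steps at most $t_j/4$, and has an endpoint at distance at least $t_j$ from $\omega$. Follow it from $\omega$ towards this endpoint, up to the first point at distance at least $t_j$. Then go back to the last earlier point at distance at most $t_j/2$. The piece between these two points lies in $A_j$ and belongs to ${\cal P}(\omega,i+j,n-j)$.

Let $\rho_j$ be an optimal function for the $r$-modulus of the latter family, restricted to $A_j$. The mean of the $\rho_j$ is admissible for ${\cal P}_\omega$. By bounded overlap, the sum of its $r$-th powers is at most $Cn^{-r}\sum_jM_r(n-j)$. Now (2.4) gives (2.5).

By (2.4) there are infinitely many multiples $n$ of $b$ with $M_r(n)\le C\log^4n$. Take such an $n$, and let $\rho$ be optimal for the $r$-modulus of ${\cal P}(\zeta,i,n)$. Fix $0<\alpha<1-1/r$. The set $E=\{\rho>n^{-\alpha}\}$ has at most $Cn^{\alpha r}\log^4n$ points. For chains which avoid $E$ we use $\rho$ restricted to the complement of $E$. For the others we use (2.5) and ${\rm Mod}_q\le{\rm Mod}_r$. This gives
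$$M_q(n)\le Cn^{-\alpha(q-r)}\log^4n+Cn^{\alpha r+1-r}\log^8n,$$
and both terms tend to zero. $\square$

We can now prove the main theorem.

**Proof of Theorem 0.3(i).** Let $y\in R_j(\Gamma)$ be the class of $({\cal K},\pi',G)$, with $\Vert G\Vert\le1$. We construct a concrete form of the Kasparov product of $D$ with $y$. For $y=1$ one may take ${\cal K}=\mathbb C$, $G=0$ and $u=1$ below, and the resulting operator is $D$ itself.

Put ${\cal H}={\cal H}_0\otimes{\cal K}$, with the product grading if $j=0$. By Fell's absorption principle it is contained in a multiple of $\lambda$. For an operator $b$ on ${\cal K}$ and $\sigma\in\Delta$, let $b_\sigma$ be the mean of $\pi'(v)b\pi'(v)^{-1}$ over $v\in\sigma$. The operator $\tilde b=\bigoplus_\sigma b_\sigma$ on ${\cal H}$ commutes with $\Gamma$. Put $\hat G=(J\otimes{\bf 1})\tilde G$.

A cut-off function on $Z$ gives a continuous equivariant family $\mu_z$ of finitely supported probability measures. Write $D_z=D_{\mu_z}\otimes{\bf 1}$. By Proposition 2.1(a) and cocompactness, there is $c>0$ such that no $D_z$ has non-zero spectrum in $(-2c,2c)$. For an operator $0\le u\le{\bf 1}$ on ${\cal K}$, even if $j=0$, define the equivariant family
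$$T_z(u)=c\,\hat G+\tilde uD_z\tilde u .$$

Consider first $u={\bf 1}$. The kernel of $D_z$ is $\chi_z\otimes{\cal K}$, where $\chi_z$ is a positive unit vector on the vertices which depends continuously and equivariantly on $z$. Let $\Pi_z$ be the projection onto this kernel. The operators $G_{\{v\}}-G$ are compact and uniformly bounded, so $(\hat G-{\bf 1}\otimes G)\Pi_z$ is compact. Modulo compacts, therefore, $\hat G$ commutes with $\Pi_z$ and is a symmetry on its range. On the complement we have $|D_z|\ge2c$, while $\Vert c\hat G\Vert\le c$. Thus
$$T_z({\bf 1})^2\ge c^2\quad\hbox{in the Calkin algebra.}\tag{2.6}$$
For the same reason, the linear path from $T_z({\bf 1})$ to $c\,\Pi_z\hat G\Pi_z+D_z$ consists of equivariant Fredholm families. The last family is the direct sum of an invertible equivariant family and a compact perturbation of the constant family $cG$. So $T_z({\bf 1})$ represents the image of $y$ in $RKK^\Gamma_j(Z;\mathbb C,\mathbb C)$.

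Next choose finite rank positive contractions $u_n\to{\bf 1}$ strongly, even if $j=0$, which asymptotically commute with $G$ and with each $\pi'(g)$ [Ar]. Put $u=s{\bf 1}+(1-s)u_n$ with $0\le s\le1$. We claim that the four operators
$$[\tilde u,D_z],\qquad[\tilde u,\hat G],\qquad({\bf 1}-\tilde u)({\bf 1}-\hat G^2),\qquad({\bf 1}-\tilde u)(\hat GD_z+D_z\hat G)$$
tend to zero in norm as $n\to\infty$, uniformly in $s$ and $z$. Each is a matrix over $\Delta$ with boundedly many non-zero entries in each row and column. These entries are, respectively, bounded scalar multiples of
$$u_\tau-u_\sigma,\qquad[u_\sigma,G_\sigma],\qquad({\bf 1}-u_\sigma)({\bf 1}-G_\sigma^2),\qquad({\bf 1}-u_\tau)(G_\tau-G_\sigma),$$
with $\tau$ and $\sigma$ incident. Each of these tends to zero, and up to unitary conjugation there are only finitely many of them. This proves the claim.

Expanding the squares, we deduce that
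$$T_z(u)^2-\big(\tilde u^2\,T_z({\bf 1})^2\,\tilde u^2+c^2({\bf 1}-\tilde u^4)\big)\longrightarrow0$$
uniformly. By (2.6), the bracketed operator is at least $c^2$ in the Calkin algebra. So for a fixed large $n$, all the $T_z(u)$ are Fredholm. From now on let $u=u_n$. The homotopy in $s$ shows that $T_z(u)$ still represents the image of $y$.

The map $\Phi(k)=\tilde u(k\otimes{\bf 1})\tilde u$ is contractive for the operator norm. For $k\ge0$,
$${\rm Tr}\,\Phi(k)=\sum_\sigma k_{\sigma\sigma}{\rm Tr}(u_\sigma^2)\le{\rm Tr}(k)\,{\rm Tr}(u).$$
Hence $\Phi$ preserves the trace class, the compact operators and, by interpolation, ${\cal C}_p$. Put $T=c\,\hat G+\Phi(D)$. By Proposition 2.1(b), $T-T_z(u)$ is compact, and so is $gTg^{-1}-T=\Phi(gDg^{-1}-D)$. Thus $T$ defines a class $x\in R_j(\Gamma)$ with the same image as $y$. By (K1), $\gamma x=\gamma y$.

Compactify the discrete set $\Delta$ to $Y=\Delta\cup\partial\Gamma$. The action on $Y$ is amenable, since it is proper on $\Delta$ and amenable on $\partial\Gamma$ [Ad]. A function $f\in C(Y)$ acts diagonally on ${\cal H}$. Its variation between incident simplices tends to zero at infinity, so $[T,f]=\Phi([D,f])$ is compact. Therefore $x$ comes from $KK_j^\Gamma(C(Y),\mathbb C)$, and (K2) gives
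$$x=\gamma x=\gamma y.$$

Finally, replace $D$ by a close approximant $D'$ from Proposition 2.1(c). The operator $T'=c\,\hat G+\Phi(D')$ is Fredholm, defines the same class, and commutes with $\Gamma$ modulo ${\cal C}_p$. The operator ${\rm sgn}(T')$ gives the required module. $\square$

**Proof of Theorem 0.3(ii).** Let $T:{\cal H}_+\to{\cal H}_-$ be the Fredholm operator of the given module. Passing to the adjoint if necessary, we may assume that its index is positive. Let $\phi:\Gamma'\to\Gamma$ be regular, translated so that $\phi(o)=o$. The first assertion is the case $\phi={\rm id}$. In this proof $d_\infty$, $a$, the rays and the moduli all refer to $\partial\Gamma'$. Fix $\Lambda\ge2$. No constant below depends on $\zeta$, $i$ or $n$.

We first attach a fan to each chain in ${\cal P}(\zeta,i,n)$. Put $s=\Lambda a^{-i-n}$. For each integer $l$ with $0\le l\le\Lambda^{-2}a^n$, let $\omega_l$ be the first point of the chain at distance at least $ls$ from its initial point. That distance is less than $(l+1)s$, so
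$$d_\infty(\omega_l,\omega_{l'})\ge(|l-l'|-1)s .\tag{2.7}$$
Choose $l$ uniformly at random, and put
$$h_0=o,\qquad h_k=\zeta(i)^{-1}\omega_l(i+k),\quad1\le k\le n .$$
The first step of this sequence is bounded by (1.1), and the others have length one.

If $l$ and $l'$ give the same $h_k$, then $d_\infty(\omega_l,\omega_{l'})\le Ca^{-i-k}$ by (1.1). So $|l-l'|\le Ca^{n-k}$ by (2.7), and $\mathbb P(h_k=h)\le Ca^{-k}$ for every $h$. Since $\phi$ is regular, $g_k=\phi(h_k)$ is a $(K,a)$-fan in $\Gamma$, with $K$ independent of the chain. Let $m$ and $E_\pm$ be given by Proposition 2.2.

For $\omega\in V_{i+n}\cap B(\zeta,\Lambda a^{-i})$ put $h(\omega)=\zeta(i)^{-1}\omega(i+n)$. By (1.1) and the doubling property, there is a constant $L$ with three properties:

- the map $\omega\mapsto h(\omega)$ is at most $L$-to-one;
- the length of $h(\omega)$ differs from $n$ by at most $L$;
- $\phi(h(\omega))$ and $\phi(h(\omega'))$ are at most $L$ apart whenever $d_\infty(\omega,\omega')\le s$.

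Define
$$w(g)=\sum_{\xi\in E_+}\sum_{\eta\in E_-}\sum_{|x|\le L}|\langle(T_{gx}-T_g)\xi,\eta\rangle|,\qquad \rho(\omega)=w(\phi(h(\omega))).$$
Let $n\ge m$. By Proposition 2.2, every chain contains two points at which one of the functions $\omega\mapsto\langle T_{\phi(h(\omega))}\xi,\eta\rangle$ differs by at least $1$. Join these points within the chain, erasing loops, and apply the triangle inequality. This shows that $\rho$ is admissible. Hence, for $r>p$,
$$M_r(n)\le L\sum_{h\in\Gamma',\ ||h|-n|\le L}w(\phi(h))^r,\qquad n\ge m .$$
For $n<m$, the doubling property shows that $M_r(n)$ is finite. Summing over $n$, and using again that $\phi$ is regular, we obtain
$$\sum_{n\le N}M_r(n)\le C+C\sum_{g\in\Gamma,\ |g|\le CN}w(g)^r .$$
Each of the finitely many terms of $w(g)$ has the form $|\langle b\,\pi(g)^{-1}\xi,\pi(g)^{-1}\eta\rangle|$, with $b=T_x-T\in{\cal C}_p$. By Corollary A.2, the right hand side is at most $CN\log^4N$.

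Thus (2.4) holds for every $\Lambda$. Proposition 2.3 and Lemma 1.1 give $Q(\Gamma')\le q$ whenever $q>r>p$. Therefore $Q(\Gamma')\le p$. $\square$

## 3. Applications

We begin with the two corollaries stated in the Introduction.

**Proof of Corollary 0.4.** By [HK] we have $\gamma=1$. Theorem 0.3(i) then represents $1$ by a tempered module. So $\Gamma$ is $K$-amenable, and $K^j(C^*_r(\Gamma))\to R_j(\Gamma)$ is an isomorphism [Cu]. The first assertion now follows from Theorem 0.3(i). The second follows from Theorem 0.3(ii), applied to the class corresponding to $1$. $\square$

**Proof of Corollary 0.5.** Let $p>Q(\Gamma)$, so that $p>1$. By Theorem 0.3(i), $\Gamma$ has a tempered $p$-summable module of index one. (Proposition 2.1 alone is enough for this.) Theorem 0.3(ii) gives $Q(\Gamma')\le p$. $\square$

Every computation of a conformal dimension now gives an exact threshold for summability. For cocompact lattices in $SO(n,1)$, $SU(n,1)$, $Sp(n,1)$ and $F_4^{-20}$, the threshold for $\gamma$ is, by [Pa1],
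$$n-1,\qquad 2n,\qquad 4n+2,\qquad 22,$$
respectively. For $Sp(n,1)$ it exceeds the virtual cohomological dimension $4n$.

The discrepancy can be arbitrarily large. Let $\Gamma_{m,k}$ be the graph product of cyclic groups of order $k\ge3$ over a cycle of length $m\ge5$. It acts geometrically on a two dimensional right-angled hyperbolic building and has the Haagerup property. By [Bo],
$$Q(\Gamma_{m,k})=1+\frac{\log(k-1)}{{\rm arccosh}((m-2)/2)} .$$
So the thresholds in Corollary 0.4 are dense in $(1,\infty)$ already among groups of virtual cohomological dimension two.

Theorem 0.3(ii) says nothing about odd modules, which have no index. For multiples of the regular representation there is a complementary obstruction. Its proof adapts the familiar use of harmonic representatives in group cohomology. For a non-amenable group, the first $\ell^p$-cohomology vanishes if and only if every $f:\Gamma\to\mathbb C$ with $\sum_{g,s}|f(gs)-f(g)|^p<\infty$ differs from a constant by an element of $\ell^p(\Gamma)$.

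**Proposition 3.1.** *Let $1<p<\infty$, and let $\Gamma$ be any finitely generated non-amenable group whose first $\ell^p$-cohomology vanishes. Then every $p$-summable module $({\cal H},\pi,F)$, odd or even, with $\pi$ contained in a multiple of $\lambda$, represents zero.*

**Proof.** Put $A(k)=|S|^{-1}\sum_{s\in S}\pi(s)k\pi(s)^{-1}$. The conjugation representation on ${\cal C}_2$ is contained in a multiple of $\lambda$, so non-amenability gives $\Vert A\Vert<1$ on ${\cal C}_2$. By interpolation, $\Vert A\Vert<1$ on ${\cal C}_p$. Thus
$$F'=F+({\bf 1}-A)^{-1}(AF-F)$$
is a self-adjoint ${\cal C}_p$-perturbation of $F$, odd in the graded case, with $AF'=F'$.

Embed ${\cal H}$ in $\ell^2(\Gamma)\otimes\ell^2$ and extend $F'$ by zero. For standard basis vectors $\xi,\eta$, the function $f(g)=\langle\pi(g)F'\pi(g)^{-1}\xi,\eta\rangle$ is harmonic. Its increments are
$$f(gs)-f(g)=\langle b_s\pi(g)^{-1}\xi,\pi(g)^{-1}\eta\rangle,\qquad b_s=\pi(s)F'\pi(s)^{-1}-F'\in{\cal C}_p .$$
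They lie in $\ell^p$, because the orbits of $\xi$ and $\eta$ are orthonormal. So $f$ tends to a constant at infinity, and is constant by the maximum principle.

Hence $F'$ commutes with $\Gamma$. Its kernel is a finite dimensional subrepresentation of a multiple of $\lambda$, and so is zero. The module defined by ${\rm sgn}(F')$ is therefore degenerate. $\square$

For the lattices and the groups $\Gamma_{m,k}$ above, the hypothesis holds when $1<p<Q(\Gamma)$ [BP]. For these groups, then, every non-zero element of $\gamma R_j(\Gamma)$, odd or even, has threshold exactly $Q(\Gamma)$ among modules contained in multiples of $\lambda$.

**Remarks 3.2.** (i) Some classes can be more summable than $\gamma$. Let $t$ generate the second factor of $\Gamma*\mathbb Z$, and let $P$ be the projection of $\ell^2(\Gamma*\mathbb Z)$ onto the reduced words ending in a positive power of $t$. Then $2P-{\bf 1}$ has finite rank commutators with the group. Its class is non-zero, since $P\lambda(t)P$ has index $-1$.

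(ii) Temperedness is needed in Theorem 0.3(ii), as the trivial representation with $F=0$ shows. The statement also fails for the semifinite modules considered in [CPS]: in the group von Neumann algebra, $F=0$ with the trivial grading has Breuer index one.

(iii) We have not decided the case $p=Q(\Gamma)$. When $\gamma\ne1$, we make no existence claim for classes outside $\gamma R_j(\Gamma)$.

## Appendix

The proof of Theorem 0.3(ii) used the following variant of Haagerup's inequality [Ha], which was extended to hyperbolic groups in [dH]. The usual inequality bounds the sum of squares of a tempered coefficient over the ball of radius $N$ by $CN^3$. That is too weak for Proposition 2.3 when $r$ is close to $1$.

**Theorem.** *Let $\Gamma$ be hyperbolic. For every non-empty finite set $X\subset\Gamma$,*
$$\Big\Vert\sum_{x\in X}\lambda(x)\Big\Vert\le C\,(1+\log|X|)^2\,\ell(X)^{1/2},\qquad \ell(X):=\sum_{x\in X}(1+|x|).\tag{A.1}$$

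We first derive the two consequences we need.

**Corollary A.1.** *Let $r>2$. If $\pi$ is tempered and $\xi,\eta$ are unit vectors, then for $N\ge2$*
$$\sum_{|g|\le N}|\langle\pi(g)\xi,\eta\rangle|^r\le C_r\,N\log^4N .$$

**Proof.** Let $0<t\le1$, and let $X$ be the set of $g$ with $|g|\le N$ and $|\langle\pi(g)\xi,\eta\rangle|>t$. For a suitable function $f$ supported on $X$ and of modulus one there,
$$t|X|\le\langle\pi(f)\xi,\eta\rangle\le\Vert\lambda(f)\Vert\le\Big\Vert\sum_{x\in X}\lambda(x)\Big\Vert .$$
If $X$ is non-empty, (A.1) gives $|X|\le CNt^{-2}(1+\log|X|)^4$. In particular $|X|\le CN^2t^{-4}$. Substituting this into the logarithm yields
$$|X|\le CN\log^4N\cdot t^{-2}(1+\log(1/t))^4 .$$
Now integrate against $rt^{r-1}dt$ over $(0,1]$. $\square$

**Corollary A.2.** *Let $1\le p<r<\infty$. If $\pi$ is tempered, $b\in{\cal C}_p$ and $\xi,\eta$ are unit vectors, then for $N\ge2$*
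$$\sum_{|g|\le N}|\langle b\,\pi(g)^{-1}\xi,\pi(g)^{-1}\eta\rangle|^r\le C_{p,r}\Vert b\Vert_p^r\,N\log^4N .$$

**Proof.** Write $b=\sum_is_i\langle\,\cdot\,,u_i\rangle v_i$, with $s_i\ge0$ and with $(u_i)$, $(v_i)$ orthonormal. Put
$$w_i(g)=\tfrac12\big(|\langle\pi(g)u_i,\xi\rangle|^2+|\langle\pi(g)v_i,\eta\rangle|^2\big).$$
Then $\sum_iw_i(g)\le1$, so by Jensen's inequality
$$|\langle b\,\pi(g)^{-1}\xi,\pi(g)^{-1}\eta\rangle|^p\le\Big(\sum_is_iw_i(g)\Big)^p\le\sum_is_i^pw_i(g).$$
Apply Corollary A.1 with exponent $2r/p$. It shows that each $w_i$ has $\ell^{r/p}$-norm at most $(CN\log^4N)^{p/r}$ on the ball of radius $N$. The triangle inequality completes the proof. $\square$

It remains to establish (A.1).

**Proof of the Theorem.** The matrix of $\sum_{x\in X}\lambda(x)$ has an entry $1$ in position $(y,z)$ when $x=yz^{-1}\in X$, and is zero elsewhere. We shall split it into pieces to which Schur's test applies. Fix a geodesic $[o,g]$ for each $g\in\Gamma$.

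For each row $y$, list the elements $x$ of $X$ in order of non-increasing $(x|y)$. Let $r_i(y)$ be the value of this product at place $2^i$. For each column $z$, list $X$ in order of non-increasing $(x^{-1}|z)$, and let $r'_j(z)$ be the value at place $2^j$.

Say that an entry $(y,z)$ has *type $(i,j)$* if $x=yz^{-1}$ has its place in $[2^i,2^{i+1})$ in the list for $y$, and in $[2^j,2^{j+1})$ in the list for $z$. There are at most $(1+\log_2|X|)^2$ types.

Fix a type, and consider the entries of this type which satisfy
$$t:=|y|-r_i(y)\ \ge\ |z|-r'_j(z).\tag{A.2}$$
Each column contains at most $2^j$ of them. We claim that each row contains at most $C\ell(X)2^{-j}$.

Fix $y$, and let $u$ be the point of $[o,y]$ at distance $t$ from $y$. It depends only on $y$ and $i$. Let $(y,z)$ be one of our entries, and let $x=yz^{-1}$. Since $(x|y)\le r_i(y)$, we have
$$t\le|y|-(x|y)=(o|x)_y .$$
The geodesic $x[o,z]$ runs from $x$ to $y$. By thinness, $u$ is within $\delta$ of the point of this geodesic at distance $t$ from $y$. In other words, $x^{-1}u$ is within $\delta$ of the point $v\in[o,z]$ at distance $|z|-t$ from $o$.

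By (A.2), $|z|-t\le r'_j(z)$. So, by thinness again, $v$ is within $\delta$ of $[o,x_1^{-1}]$ for each of the first $2^j$ elements $x_1$ in the list for $z$.

Choose a vertex $u'\in\Gamma$ nearest to $u$. We have shown that $x^{-1}u'$ lies in the $(2\delta+1)$-neighbourhood of at least $2^j$ of the geodesics $[o,x_1^{-1}]$, $x_1\in X$. The numbers of vertices in these neighbourhoods add up to at most $C\ell(X)$. Hence there are at most $C\ell(X)2^{-j}$ possibilities for $x^{-1}u'$, and so for $x$. This proves the claim.

By Schur's test, the matrix formed by these entries has norm at most
$$\big(2^j\cdot C\ell(X)2^{-j}\big)^{1/2}=(C\ell(X))^{1/2}.$$
The entries of type $(i,j)$ which violate (A.2) are treated in the same way, after interchanging rows and columns and replacing $X$ by $X^{-1}$. Summing over the types gives (A.1). $\square$
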